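# Repulsion, half-space theorems, and the ends of positive solutions of Δu − u + uᵖ = 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the normal stress of any bounded positive solution of $\Delta u-u+u^p=0$ in $\mathbb R^N$ is nonnegative on every hyperplane, up to a tangential divergence. From this we deduce a structure theorem of Meeks–Korevaar–Kusner–Solomon type, for every $N\ge2$ and $p>1$. A solution of linear growth that does not shed isolated spikes has finitely many ends. These ends are asymptotic to half-lines with distinct directions, and they carry positive forces in equilibrium. There is no one-ended solution, and two-ended solutions are axially symmetric. For the planar cubic equation, using a classification of Wei and Yang, we show that every end converges exponentially to a Dancer solution or to the line soliton. We also prove a half-space theorem for $N\le3$, a Gidas–Ni–Nirenberg theorem under an optimal growth condition, and a conjecture of Gui, Malchiodi and Xu for all $N$ and $p$.

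## 1. Introduction

Let $N\ge2$ and $p>1$. A *solution* is a bounded positive $C^2$ solution of
$$\Delta u+f(u)=0\quad\text{in }\mathbb R^N,\qquad f(u)=u^p-u. \tag{1}$$
Boundedness is automatic for subcritical $p$, in particular in the plane [PQS]. Put $F(u)=\frac{u^{p+1}}{p+1}-\frac{u^2}2$.

A *ground state* is a solution that is radial about some point and tends to $0$ at infinity. A solution is *cylindrical* if, in suitable coordinates $X=(x,z)\in\mathbb R^{N-1}\times\mathbb R$, it tends to $0$ as $|x|\to\infty$, uniformly in $z$. Its Hamiltonian
$$H[u]=\int\Big(\tfrac12|\nabla_xu|^2-\tfrac12u_z^2-F(u)\Big)dx$$
does not depend on $z$ [G, GMX].

### Previous results

Solutions that tend to zero at infinity are ground states [GNN]. Dancer [D] found cylindrical solutions that are periodic in $z$. Del Pino, Kowalczyk, Pacard and Wei [DKPW] and Malchiodi [Ma] glued these into solutions with several ends.

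The paper [DKPW] was motivated by the classification problem for (1). It proposes a dictionary with constant mean curvature surfaces, in which Dancer solutions correspond to Delaunay surfaces. On the geometric side the gluing constructions have a converse [Me, KKS]: embedded annular ends are asymptotically Delaunay, one end is impossible, and two ends force rotational symmetry.

For (1), the rigidity results I know of for nondecaying solutions start from an assumed confinement, periodicity or limiting behaviour.

- Gui, Malchiodi and Xu [GMX] proved that a cylindrical solution is axially symmetric if $H\ne0$ or if it is even in $z$. They conjectured that $H=0$ only for ground states.
- Farina, Malchiodi and Rizzi [FMR] proved this conjecture under additional decay assumptions.
- Wei and Yang [WY] recently classified all cylindrical solutions when $N=2$ and $p=3$. Their theorem is recalled in Section 7.

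### New results

We assume nothing about where the solution is concentrated. Define
$$\Lambda(u)=\lim_{R\to\infty}\ \inf\Big\{\int_{\partial\Omega}u^2:\ \Omega\supset B_R\text{ smooth, open and bounded}\Big\}\le\liminf_{R\to\infty}\frac1R\int_{B_R}u^2 .$$

**Theorem 1 (structure of ends).** *Let $u$ be a solution with $\Lambda(u)<\infty$. Suppose that no sequence of translates of $u$ converges locally uniformly to a ground state. Then there are finitely many half-lines $\ell_j=a_j+\mathbb R_+\tau_j$, $1\le j\le k$, with $k\ge2$ and pairwise distinct unit directions $\tau_j$, and numbers $H_j>0$, such that:*

1. *$u(X)\le Ce^{-c\,\operatorname{dist}(X,\bigcup\ell_j)}$.*
2. *Every subsequential limit of $u(a_j+t\tau_j+\cdot)$ as $t\to+\infty$ is a cylindrical solution, rotationally symmetric about $\mathbb R\tau_j$, with Hamiltonian $H_j$.*
3. *$\sum H_j\tau_j=0$ and $\sum H_j\,a_j\wedge\tau_j=0$.*
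4. *If a unit vector $e$ is orthogonal to all the $\tau_j$, then $u$ is symmetric about a hyperplane orthogonal to $e$. If $k=2$, then $u$ is cylindrical and axially symmetric.*

Conversely, conclusions 1 and 2 imply both hypotheses, so the theorem characterizes multiple-end solutions. If $u$ is not itself a ground state, the second hypothesis holds as soon as $\{u>\epsilon\}$ has finitely many components for one $\epsilon\in(0,1)$. The angle between two ends can be arbitrarily small [DKPW], but by Theorem 1 it is never zero.

**Theorem 2 (planar cubic equation).** *Let $N=2$ and $p=3$ in Theorem 1. For each $j$ there is a Dancer solution or a line soliton $U_j$, with axis containing $\ell_j$, such that $|u-U_j|\le Ce^{-c|X|}$ in a cone around $\ell_j$.*

**Theorem 3 (radial symmetry without decay).** *If $\Lambda(u)=0$, then $u$ is a ground state. This applies in particular if $\int_{B_R}u^2=o(R)$ along a sequence $R\to\infty$.*

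Dancer's solutions show that $o(R)$ cannot be replaced by $O(R)$.

**Theorem 4 (half-space theorem).** *Let $u$ be a solution with $\sup_{\{x_1>0\}}u<1$. Assume that $N\le3$, or that $\int_{B_R}u^2=O(R)$. Then $u$ is symmetric about a hyperplane $\{x_1=\lambda\}$ and strictly decreasing in $|x_1-\lambda|$.*

This is an analogue of the half-space theorems for minimal surfaces [HM] and for the Allen–Cahn equation [HLSWW]. It shows that the classification in [WY] needs smallness on one side only.

**Corollary 5 (the Gui–Malchiodi–Xu conjecture).** *Every cylindrical solution is axially symmetric and has $H\ge0$. Equality holds only for ground states.*

All these results rest on Proposition 3.1, which plays the role that Modica's inequality plays for the Allen–Cahn equation. The chords used there are reminiscent of Brock's continuous Steiner symmetrization [B]. Blowing down the stress tensor, as we do in Section 5, is familiar from the Allen–Cahn theory [W].

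Only Theorem 2 uses the preprint [WY]. For $(N,p)\ne(2,3)$ I do not prove that the limits in Theorem 1 are periodic.

## 2. Preliminaries

Solutions are real analytic. Harnack's inequality and Schauder estimates give
$$|\nabla u|+|D^2u|\le Cu, \tag{2}$$
with $C$ depending only on $N$, $p$ and $\sup u$. A uniformly bounded sequence of solutions therefore subconverges in $C^2_{\rm loc}$, either to a solution or to $0$.

If $u\le\theta<1$ in $B_r(X)$, then $\Delta u\ge a^2u$ there, with $a^2=1-\theta^{p-1}$. Comparison with the radial solution of $\Delta v=a^2v$ gives $u(X)\le C_{a'}e^{-a'r}$ for each $a'<a$. Hence $K=\{u\ge\frac12\}$ is nonempty. Applying the estimate twice,
$$u(X)\le C_\eta e^{-(1-\eta)\operatorname{dist}(X,K)}\qquad(0<\eta<1). \tag{3}$$

**Lemma 2.1.** *No solution satisfies $\partial_eu>0$ everywhere.*

*Proof.* Let $\zeta=e^{-\eta|X|}$. The equation gives
$$\int|\nabla(u\zeta)|^2+u^2\zeta^2=\int u^{p+1}\zeta^2+\eta^2\int u^2\zeta^2 .$$
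In particular $(1-\eta^2)\int u^2\zeta^2\le\int u^{p+1}\zeta^2$. If $\partial_eu>0$, the linearized equation has a positive solution. Then $u$ is stable, so the left side of the display is at least $p\int u^{p+1}\zeta^2$. For small $\eta$ these facts are incompatible. ∎

The stress tensor is
$$T=T[u]=\big(\tfrac12|\nabla u|^2-F(u)\big)I-\nabla u\otimes\nabla u .$$
For any smooth positive $v$ we have $\operatorname{div}T[v]=-(\Delta v+f(v))\nabla v$. For a solution, therefore, $\operatorname{div}T=0$ and $|T|\le Cu^2$.

## 3. The repulsion inequality

Fix a unit vector $e$ and coordinates $X=(x_1,y)$ with $x_1=X\cdot e$. Put
$$m_\infty(y)=\inf_{x_1}u(x_1,y),\qquad u^\pm=u(\lambda\pm s,y),\qquad W(\lambda,s,y)=u^+-u^-.$$
We write $\nabla W$ for the gradient in $(s,y)$.

A *chord* with midpoint $\lambda$ and level $t$ is a triple $(\lambda,s,y)$, with $s>0$, such that:

- $u^+=u^-=t$, and $u(\cdot,y)>t$ on $(\lambda-s,\lambda+s)$;
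- $\alpha:=-\partial_su^+>0$ and $\beta:=-\partial_su^->0$.

Let $\mathcal C$ be the set of chords. We write $\int_{\mathcal C}g$ for $\iint\sum g\,dt\,dy$, where the sum runs over the chords with given $(t,y)$.

**Proposition 3.1.** *Let $u$ be any solution. There is a measurable vector field $b_e\perp e$, with $|b_e|\le Cu^2$, such that*
$$\mu_e:=T(e,e)+\operatorname{div}b_e$$
*is a nonnegative measure on $\mathbb R^N$. More precisely, with $\gamma=\frac12-\frac1{p+1}$, every $0\le\varphi\in C_c^\infty$ satisfies*
$$\int\varphi\,d\mu_e\ \ge\ \gamma\int\varphi\,m_\infty^2\,dX+\int_{\mathcal C}\varphi(\lambda,y)\frac{|\nabla W|^2}{4\alpha}. \tag{4}$$

*Proof.* Fix $\lambda$, and for $s\ge0$ set
$$m(s,y)=\min_{|h|\le s}u(\lambda+h,y).$$

*Step 1: $m$ is a monotone supersolution.* Clearly $m_s\le0$, and (2) gives $|\nabla m|\le Cm$. Since $m=\min_{|\sigma|\le1}u(\lambda+\sigma s,y)$, it is uniformly semiconcave in $(s,y)$.

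Suppose that the minimum at $(s_0,y_0)$, with $s_0>0$, is attained at $h_0$. Consider
$$u\big(\lambda+h_0\pm(s-s_0),\,y\big), \tag{5}$$
where the sign is that of $h_0$ (either sign if $h_0=0$). This function solves (1) in $(s,y)$ and touches $m$ from above at $(s_0,y_0)$. So $\Delta m+f(m)\le0$ wherever $m$ is twice differentiable. By semiconcavity, the same holds in distributions.

As $s\to\infty$, $m$ decreases to $m_\infty$ locally uniformly. Semiconcavity gives almost everywhere convergence of the gradients of the translates in $s$. Moreover $\Delta_ym_\infty+f(m_\infty)\le0$.

*Step 2: the stress of $m$.* Let
$$V=T[m]\partial_s=\big(\tfrac12|\nabla_ym|^2-\tfrac12m_s^2-F(m),\ -m_s\nabla_ym\big).$$
The mollifications $m^\epsilon$ satisfy $m_s^\epsilon\le0$, and $\Delta m^\epsilon+f(m^\epsilon)\le o(1)$ uniformly. Passing to the limit in the formula for $\operatorname{div}T[m^\epsilon]$ shows that $\nu_\lambda:=-\operatorname{div}V$ is a nonnegative measure on $\{s>0\}$.

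By (5), at points of differentiability the first component of $V$ equals $T_{11}(\lambda+h_0,y)$. It therefore tends to $T_{11}(\lambda,y)$ as $s\to0$. Integrating over $0<s<\infty$ gives, in distributions in $y$,
$$T_{11}(\lambda,\cdot)+\operatorname{div}_y\int_0^\infty m_s\nabla_ym\,ds=\bar\nu_\lambda+\tfrac12|\nabla m_\infty|^2-F(m_\infty).$$
Here $\bar\nu_\lambda$ is the projection of $\nu_\lambda$ to the $y$-variables.

Since $m_\infty$ is a supersolution,
$$-\operatorname{div}(m_\infty\nabla m_\infty)\ge m_\infty^{p+1}-m_\infty^2-|\nabla m_\infty|^2.$$
Define
$$b_e(\lambda,y)=\int_0^\infty m_s\nabla_ym\,ds-\frac{m_\infty\nabla m_\infty}{p+1}. \tag{6}$$
Then $|b_e|\le C\int m|m_s|\,ds+Cm_\infty^2\le Cu^2$, and
$$T_{11}(\lambda,\cdot)+\operatorname{div}_yb_e(\lambda,\cdot)\ge\bar\nu_\lambda+\gamma m_\infty^2. \tag{7}$$

*Step 3: the contribution of chords.* For $(\lambda,s,y)$ near a chord we have $m=\min(u^+,u^-)$ and $\mathcal C=\{W=0\}$. Where $\nabla W\ne0$, put $\mathbf n=\nabla W/|\nabla W|$. Substituting $\nabla u^+=\nabla u^-+|\nabla W|\mathbf n$ gives, on $\{W=0\}$,
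$$(T[u^+]-T[u^-])\partial_s\cdot\mathbf n=\tfrac12(\alpha+\beta)|\nabla W|.$$
Thus, near a chord, $\nu_\lambda\ge\frac12(\alpha+\beta)|\nabla W|^2\delta(W)\,ds\,dy$.

The map $(\lambda,s)\mapsto(u^+,u^-)$ has Jacobian $2\alpha\beta$. After integration in $\lambda$, the lower bound becomes the measure
$$\frac{\alpha+\beta}{4\alpha\beta}|\nabla W|^2\,dt\,dy\quad\text{on }\mathcal C.$$
Integrating (7) in $\lambda$ now gives (4). ∎

**Lemma 3.2 (rigidity).** *If $\mu_e=0$, then $u$ is symmetric about some hyperplane $\{x_1=\lambda\}$. On each line parallel to $e$, it decreases strictly to $0$ as a function of $|x_1-\lambda|$.*

*Proof.* By (4), $m_\infty=0$, and $\nabla W=0$ on $\mathcal C$. Since $\partial_\lambda W=-(\alpha+\beta)$, the set $\mathcal C$ is locally a graph $\lambda=\lambda(s,y)$. This function has zero gradient, so it is locally constant. By analyticity, the midpoint of any chord defines a hyperplane of symmetry of $u$.

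Two different midpoints would make $u$ periodic in $x_1$, contradicting $m_\infty=0$. So all chords have the same midpoint.

By Sard's theorem, every bounded component of a set $\{u(\cdot,y)>t\}$ contains a chord. Suppose there are no chords. Then each $u(\cdot,y)$ is quasiconvex and positive with infimum $0$, so it is monotone and nonconstant. The set of $y$ for which it increases and the set for which it decreases are closed and disjoint. Hence $u$ is monotone in $x_1$. This contradicts the strong maximum principle and Lemma 2.1.

So a chord exists; let $\lambda$ be its midpoint. Suppose $u(a,y)<u(a',y)$ with $\lambda\le a<a'$. Since $\inf_{x_1>a'}u(x_1,y)=0$, there is a chord inside $(a,\infty)$, which is impossible. Strict monotonicity follows from the strong maximum principle. ∎

Suppose that $\mu_e=0$ for all $e$ in a subspace $E$. Applying the lemma to an orthonormal basis of $E$ shows that $u$ has a unique maximum on each slice parallel to $E$. Every one of the symmetry hyperplanes passes through these maxima. Hence *$u$ is radially decreasing to $0$ in the $E$-variables, about a centre that does not depend on the slice.*

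**Lemma 3.3 (closedness).** *Let uniformly bounded solutions $u_n$ converge locally to a solution $v$. If $\mu_e[u_n](B_R)\to0$ for every $R$, then $\mu_e[v]=0$.*

*Proof.* For fixed $s_0$, formula (6) gives
$$b_e=\int_0^{s_0}m_s\nabla_ym\,ds+O\big(m(s_0,y)^2\big).$$
By semiconcavity, the integral for $u_n$ converges in $L^1_{\rm loc}$ to the integral for $v$. Let $n\to\infty$ and then $s_0\to\infty$. With $m_\infty=m_\infty[v]$, we obtain
$$\gamma\int\varphi\,m_\infty^2\le\int\varphi\,d\mu_e[v]\le C\int|\nabla\varphi|\,m_\infty^2 .$$
By approximation we may take $\varphi=e^{-\eta|X|}$ with $C\eta<\gamma$. This gives $m_\infty=0$, and then $\mu_e[v]=0$. ∎

**Lemma 3.4 (flux bound).** *Let $\Omega$ be smooth, open and bounded, and let $S$ be a slab of width $2r$ orthogonal to $e$. Then*
$$\mu_e(\Omega\cap S)\le C(1+r)\int_{\partial\Omega}u^2.$$
*In particular $\mu_e(S)\le C(1+r)\Lambda(u)$.*

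*Proof.* Choose $\chi(x_1)$ with $0\le\chi'\le1$, $\chi'=1$ on $S$, and $|\chi|\le r+1$. We have $\operatorname{div}T=0$ and $b_e\perp e$. So for $\zeta\in C_c^\infty(\Omega)$,
$$\int\zeta\chi'\,d\mu_e=-\int(\chi\,Te+\chi'b_e)\cdot\nabla\zeta .$$
Let $\zeta\uparrow1_\Omega$ through functions of the distance to $\partial\Omega$. ∎

## 4. The symmetry theorems

**Proof of Theorem 3.** By Lemma 3.4, $\mu_e=0$ for every $e$. Apply the remark after Lemma 3.2 with $E=\mathbb R^N$. ∎

**Proof of Theorem 4.** We have $u\le Ce^{-cx_1}$, so $m_\infty=0$. Integrating $\operatorname{div}(Te)=0$ over $x_1>\lambda$ shows that the left side of (7) equals $\operatorname{div}_yJ_\lambda$, where
$$J_\lambda(y)=b_e(\lambda,y)-\int_\lambda^\infty\partial_1u\,\nabla_yu\,dx_1 .$$

For almost every $(\lambda,y)$ we rewrite both terms using the level $t$ as the integration variable.

- The second term, with its sign, is $\int\sum\pm\nabla_yu\,dt$. The sum runs over those endpoints of the components of $\{u(\cdot,y)>t\}$ that lie to the right of $\lambda$. Right endpoints have sign $+$ and left endpoints have sign $-$.
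- By (5) and (6), the first term is $-\int_0^{u(\lambda,y)}\nabla_yu(x_t,y)\,dt$. Here $x_t$ is the endpoint nearest to $\lambda$ of the component containing $\lambda$.

So the component containing $\lambda$ contributes $\nabla_yW$ if its midpoint exceeds $\lambda$. It contributes zero otherwise, including when it is unbounded. Consequently
$$J_\lambda(y)=\int\sum_{\text{chords with midpoint}>\lambda}\nabla_yW\,dt .$$

Fix $\lambda_0\in\mathbb R$ and a compactly supported Lipschitz function $\zeta(y)$. Let $\chi(\lambda)=(\lambda-\lambda_0)_+$. Integrating over $\lambda>\lambda_0$ shows that
$$I:=\int_{\{x_1>\lambda_0\}}\zeta^2d\mu_e=-2\int_{\mathcal C}\chi(\lambda)\,\zeta\,\nabla\zeta\cdot\nabla_yW$$
is finite. By Cauchy–Schwarz and (4),
$$I\le16\int_{\mathcal C}|\nabla\zeta|^2\chi(\lambda)^2\alpha .$$
Now use $\chi(\lambda)\le\chi(\lambda+s)$ and change variables from $t$ to the right endpoint of the chord. By (2),
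$$I\le C\int|\nabla\zeta|^2E(y)\,dy,\qquad E(y)=\int\chi(x_1)^2u^2\,dx_1 .$$

The function $E$ is bounded, so $\int_{|y|<R}E\le CR^2$ when $N\le3$. Under linear growth, splitting the $x_1$-integral at $C\log R$ gives $\int_{|y|<R}E\le CR\log^2R$. In both cases, logarithmic cutoffs $\zeta\to1$ make the right side tend to zero. Since $\lambda_0$ is arbitrary, $\mu_e=0$, and Lemma 3.2 applies. ∎

**Proof of Corollary 5.** By (3), $u\le Ce^{-c|x|}$. The preceding proof gives $\mu_e=0$ for every $e\perp e_z$, so $u$ is axially symmetric.

Since $b_{e_z}\perp e_z$, we have $\int\zeta(z)\,d\mu_{e_z}=H\int\zeta\,dz$. Hence $H\ge0$.

If $H=0$, then $\mu_{e_z}=0$, and Lemma 3.2 shows that $u\to0$ along the axis. Then $u\to0$ at infinity. By (3) and Theorem 3, $u$ is a ground state. ∎

## 5. Finitely many asymptotic directions

In Sections 5 and 6, $u$ satisfies the hypotheses of Theorem 1. Let $\mu$ be the sum of the measures $\mu_e$ over a fixed orthonormal basis.

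**Lemma 5.1.** *For all $r\ge r_0$, where $r_0$ depends only on $u$,*
$$\int_{B_r(X)}u^2\le Cr\quad(X\in\mathbb R^N),\qquad \mu(B_r(X))\ge cr\quad(X\in K).$$

*Proof.* We first claim that there is $\rho$ with $\mu(B_\rho(X))\ge c$ for all $X\in K$. Otherwise, by Lemma 3.3, some translates of $u$ converge to a solution $v$ with $\mu[v]=0$. By Lemma 3.2, $v$ tends to zero at infinity. So $v$ is a ground state, contrary to the hypothesis.

The claim and (3) give
$$u(X)^2\le C\int e^{-c|X-X'|}\,d\mu(X'). \tag{8}$$
Lemma 3.4 gives $\mu(B_r(X))\le Cr$ for all $X$ and all $r\ge1$. With (8), this proves the upper bound.

Now let $X\in K$ and $r>\rho$. Apply Lemma 3.4 with $\Omega=B_r(X)$ and slabs of width $2\rho$. It gives $\int_{\partial B_r(X)}u^2\ge c$. Integrating in $r$ and using (8), we get for large $r$
$$cr\le\int_{B_r(X)}u^2\le C\mu(B_{2r}(X))+Cre^{-cr}.\qquad∎$$

By Lemma 5.1, the measures $R^{N-1}T(RX)\,dX$ subconverge as $R\to\infty$. Call any limit $\mathsf T$ a *blow-down*. It is divergence free.

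The term $\operatorname{div}b_e$ disappears under this scaling, so $\mathsf T(e,e)=\lim R^{-1}\mu_e(R\,\cdot)$. Thus $\mathsf T$ is positive semidefinite.

By Lemma 5.1 and (3), $K/R$ converges to $\operatorname{supp}\mathsf T$ locally in the Hausdorff sense. Moreover $\mathsf T$ has no atoms, and
$$\operatorname{tr}\mathsf T\big(\overline{B_r(X)}\big)\ge cr\qquad(X\in\operatorname{supp}\mathsf T,\ r>0). \tag{9}$$

**Lemma 5.2.** *Every blow-down has the form $\sum_{j=1}^k\Theta_j\,\tau_j\otimes\tau_j\,\mathcal H^1|_{\mathbb R_+\tau_j}$, with distinct unit vectors $\tau_j$, $\Theta_j\ge c$ and $2\le k\le C$.*

*Proof.* Take $0\le g\in C_c^\infty(\mathbb R)$ with $g\not\equiv0$. By Lemma 3.4, the measure
$$\sigma=\int_{S^{N-1}}g(X\cdot e)\,\mu_e\,de$$
is finite. With $\hat X=X/|X|$, it has the form $\sigma=T:A+\operatorname{div}b$, where
$$A(X)=\int_{S^{N-1}} g(X\cdot e)\,e\otimes e\,de=\frac{c_0(I-\hat X\otimes\hat X)+o(1)}{|X|},\qquad |b|\le\frac{Cu^2}{|X|},$$
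as $|X|\to\infty$, with $c_0>0$.

Test $\sigma$ with $\zeta(X/R)$, where $\zeta\in C_c^\infty(\mathbb R^N\setminus\{0\})$. Since $\sigma$ is finite, the limit is
$$\int\zeta\,|X|^{-1}(I-\hat X\otimes\hat X):d\mathsf T=0.$$
Semidefiniteness now forces $\mathsf T=\hat X\otimes\hat X\operatorname{tr}\mathsf T$.

Testing $\operatorname{div}\mathsf T=0$ with vector fields parallel to $\hat X$ gives $\operatorname{tr}\mathsf T=dr\otimes\varrho$ in polar coordinates, with $\varrho(S^{N-1})\le C$. Letting $r\to0$ in (9) shows that each point of $\operatorname{supp}\varrho$ is an atom of mass at least $c$.

Finally, $\mathsf T\ne0$ by Lemma 5.1, and $\operatorname{div}\mathsf T=0$ gives $\sum\Theta_j\tau_j=0$. So $k\ge2$. ∎

**Lemma 5.3.** *Choose a blow-down with maximal $k$. Then $\operatorname{dist}(X,\bigcup\mathbb R_+\tau_j)=o(|X|)$ for $X\in K$.*

*Proof.* Let this blow-down be taken along $R_n$. Let $\Gamma_j(\eta)$ be the open cone of angle $\eta$ about $\tau_j$. Take $\eta$ so small that the cones $\Gamma_j(4\eta)$ are disjoint.

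Suppose that $K\setminus\bigcup\Gamma_j(\eta)$ is unbounded. Let $X_n$ be a point of this set with least modulus $R_n'\ge R_n$. By Hausdorff convergence, $R_n'/R_n\to\infty$.

Let $\psi_j$ be a $0$-homogeneous cutoff, equal to $1$ on $\Gamma_j(2\eta)$ and vanishing outside $\Gamma_j(3\eta)$. Put
$$\mathbf f_j(r)=\int_{\partial B_r}\psi_j\,T\hat X .$$
For $2R_n\le r\le R_n'/2$, estimate (3) gives
$$\mathbf f_j'(r)=\int_{\partial B_r}T\nabla\psi_j=O(e^{-cr}).$$
Hence $\mathbf f_j\to\Theta_j\tau_j$ uniformly on this range.

Now take a blow-down along $R_n'$. Its rays lie in the closures of the cones $\Gamma_j(\eta)$. The weighted directions of the rays in the $j$-th cone add up to $\Theta_j\tau_j$, so each cone contains at least one ray. By maximality of $k$, it contains exactly one, which must be $\mathbb R_+\tau_j$.

But $X_n/R_n'$ accumulates at a unit vector that lies in the support and outside all the open cones. This is a contradiction. ∎

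## 6. Each direction carries exactly one straight end

So far, a direction $\tau_j$ could carry several strands that separate sublinearly. We now exclude this.

Choose coordinates $(x,z)$ with $\tau_j=e_z$, and call a vector *horizontal* if it is orthogonal to $e_z$. Fix $\eta_0$ so that $\{|x|\le3\eta_0z\}$ contains no other $\tau_l$. Let $\psi(x/z)$ be a cutoff equal to $1$ on $\Gamma=\{|x|\le\eta_0z\}$ and vanishing for $|x|\ge2\eta_0z$. By Lemma 5.3 and (3),
$$|x|=o(z)\ \text{ on }K\cap\operatorname{supp}\psi,\qquad u=O(e^{-cz})\ \text{ on }\operatorname{supp}\nabla\psi. \tag{10}$$

### Step 1. $\mu_e(\Gamma)<\infty$ for horizontal $e$

Write $x_1=X\cdot e$. Let $\varphi(x_1)$ be smooth, with $\varphi(0)=\varphi'(0)=0$, $0\le\varphi''\le1$, and $\varphi''$ compactly supported. Let $\zeta(z)$ be a standard cutoff equal to $1$ on $[2,Z]$ and supported in $[1,2Z]$.

Test $\operatorname{div}T=0$ with the vector field $\psi\,(\zeta\varphi'e-\zeta'\varphi\,e_z)$. The mixed terms cancel, and (10) gives
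$$\int\psi\zeta\varphi''\,d\mu_e=\int\psi\,\zeta''\varphi\,T_{zz}-\int\psi\,\zeta'\varphi''\,b_e\cdot e_z+O(1),$$
uniformly in $\varphi$ and $Z$.

The region $1\le z\le2$ contributes $O(1)$. On $Z\le z\le2Z$, the second integral is at most $CZ^{-1}\int\psi u^2\le C$. The first integral there is at most
$$CZ^{-2}\sup|\varphi'|\int_{\{Z\le z\le2Z\}}\psi\,|x|\,u^2,$$
which tends to $0$ by (10) and Lemma 5.1. Let $Z\to\infty$, and then let $\varphi''\uparrow1$.

### Step 2. Decomposition into strands

Let $\mathcal A$ be the set of nonzero limits of $u(P_n+\cdot)$, where $P_n\in\Gamma$ and $P_n\to\infty$. The set $\mathcal A\cup\{0\}$ is compact and translation invariant.

By Step 1 and Lemmas 3.2 and 3.3, each $v\in\mathcal A$ is radially decreasing to zero about a vertical axis. By the strong maximum principle and Hopf's lemma, $\nabla_xv$ vanishes only on the axis, and $D_x^2v<0$ there. We need three uniform facts.

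- *The set $\{v\ge\frac12\}$ lies within a fixed distance of the axis.* Otherwise a limit of translates would give an element of $\mathcal A$ that is at least $\frac12$ on a horizontal hyperplane. By (3), the elements of $\mathcal A$ are therefore cylindrical, with uniform exponential decay.
- *$H[v]\ge c$.* Indeed, $H$ is continuous on the compact set $\{v\in\mathcal A:v(0)\ge\frac12\}$. It is positive there by Corollary 5, since $\mathcal A$ contains no ground state.
- *$v\ge2\delta$ on the axis, for a fixed $\delta>0$.* This follows from $H[v]\le C\int v^2dx$ and the uniform decay.

Consider $\mathcal Z=\{P\in\Gamma:\nabla_xu(P)=0,\ u(P)\ge\delta\}$. By compactness, as $z\to\infty$ on $\mathcal Z$:

- $u\ge2\delta-o(1)$;
- $D_x^2u\le-cI$, and $\partial_z\nabla_xu\to0$;
- the distance between distinct points of $\mathcal Z$ at the same height tends to infinity.

So the projection $\mathcal Z\cap\{z>z_0\}\to(z_0,\infty)$ is a proper local diffeomorphism for large $z_0$. Hence this set consists of $n\ge1$ graphs $x=\xi_i(z)$, with
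$$\xi_i'\to0,\qquad|\xi_i-\xi_j|\to\infty\quad(i\ne j).$$
Again by compactness, $K\cap\Gamma$ lies within a bounded distance of these graphs. We call them *strands*.

### Step 3. $n=1$

Suppose that $n\ge2$. Put
$$D(z)=\min_{i\ne j}|\xi_i-\xi_j|,\qquad d_i=|x-\xi_i(z)|,\qquad d=\min_id_i,\qquad\omega_{ij}=\frac{\xi_i-\xi_j}{|\xi_i-\xi_j|}.$$
Then $D\to\infty$ and $D=o(z)$. All asymptotic notation below refers to $z\to\infty$. We derive equations of motion for the strands and then use a virial argument.

*The field of a strand.* We have $u=G*u^p$, where $G$ is the Green function of $1-\Delta$. Recall that $G(r)=e^{-r+O(\log r)}$ and $G'/G\to-1$ as $r\to\infty$. Define
$$u_i=G*\big(u^p\,1_{\{z>z_0,\ d_i<D/2\}}\big),\qquad u_0=u-\sum_{i=1}^n u_i .$$
At points $P$ with $d\le D$, we claim that
$$\begin{aligned}
&u_i+|\nabla u_i|\le e^{-\min(d_i,2D)+o(D)},\qquad u_0+|\nabla u_0|\le e^{-d-cD},\\
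&u_i\ge e^{-d_i-o(D)}\quad\text{if }d_i\le D,\\
&\nabla u_i=\Big(\frac{(\xi_i-x,\,0)}{d_i}+o(1)\Big)u_i\quad\text{if }D/4\le d_i\le D.
\end{aligned}\tag{11}$$

Sources outside $B_{3D}(P)$ contribute at most $e^{-3D+o(D)}$. On the scale $D$, the strands are within $o(D)$ of vertical lines. By (3), the integrand at $P'\in B_{3D}(P)$ is at most
$$\exp\big(-|P-P'|-p\,d(P')+o(D)\big),$$
apart from the integrable singularities of $G$ and $G'$. The triangle inequality and $p>1$ give the first line of (11). A unit ball around $(\xi_i(z),z)$ gives the second line.

For the third line, note that $|P-P'|+p\operatorname{dist}(P',\text{line})$ has a unique minimum in $P'$, at the foot of the perpendicular from $P$. So for each fixed $\epsilon>0$, the sources of $u_i$ farther than $\epsilon D$ from $(\xi_i(z),z)$ contribute $o(u_i)$ to both $u_i$ and $\nabla u_i$. This proves (11).

*Forces.* Let $\kappa$ be smooth and nondecreasing, with $\kappa=0$ on $[0,\frac14]$, $\kappa(1-t)=1-\kappa(t)$ and $\kappa'(\frac12)>0$. Let $\vartheta$ be a cutoff equal to $1$ on $[0,0.6]$ and to $0$ beyond $0.7$. Set
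$$\chi_i=\kappa(u_i/u)\,\vartheta(d_i/D).$$
By (11), $\chi_i=1$ for $d_i\le D/4$, and $|\nabla\chi_i|\le C$. Also $d_i\le d+o(D)$ on $\operatorname{supp}\chi_i$.

Let $\epsilon(z)\to0$ so slowly that $\epsilon D$ dominates $\log D$ and all the $o(D)$ terms. In each horizontal slice, define the lenses
$$\mathcal W_{ij}=\{d_i,d_j\le(\tfrac12+\epsilon)D\}.$$

At a point of $\operatorname{supp}\chi_i$ where $\kappa'(u_i/u)\ne0$, some $j\ne i$ has $u_j\ge cu$. Hence $d_i,d_j\le d+o(D)$ there. It follows that on $\operatorname{supp}\nabla\chi_i$, outside the lenses, we have $d\ge\frac12(1+\epsilon)D$. This part contributes at most $e^{-(1+\epsilon/2)D}$ to $\int|T||\nabla\chi_i|\,dx$.

A nonempty lens $\mathcal W_{ij}$ has $|\xi_i-\xi_j|=D+o(D)$ and lies within $o(D)$ of the midpoint of $\xi_i$ and $\xi_j$. By the parallelogram law, every other $d_l$ is at least $0.8D$ on it. So on $\mathcal W_{ij}$, (11) gives
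$$u=(u_i+u_j)\big(1+O(e^{-cD})\big),\qquad\nabla u=(u_i-u_j)\,\omega_{ij}+o(u).$$
Consequently
$$\nabla\frac{u_i}u=\frac{2u_iu_j}{u^2}\,\omega_{ij}+o(1),\qquad T\omega_{ij}=2u_iu_j\,\omega_{ij}+o(u^2).$$

Define
$$\Phi_{ij}=\Phi_{ji}=\int_{\mathcal W_{ij}}\kappa'\Big(\frac{u_i}{u_i+u_j}\Big)\frac{4u_i^2u_j^2}{(u_i+u_j)^2}\,dx,\qquad\mathcal E=\sum_{i<j}\Phi_{ij}.$$
On the segment joining a closest pair there is a point, within $o(D)$ of the midpoint, where $u_i=u_j$. A small fixed ball around this point shows that $\mathcal E\ge e^{-D-o(D)}$. Altogether,
$$\int|T||\nabla\chi_i|\,dx\le C\mathcal E,\qquad\int T\nabla\chi_i\,dx=\sum_{j\ne i}\Phi_{ij}\,\omega_{ij}+o(\mathcal E). \tag{12}$$

*Equations of motion.* Define
$$h_i=\int\chi_iT_{zz}\,dx,\qquad q_i=\int\chi_iT_{xz}\,dx,\qquad h_i\bar\xi_i=\int x\,\chi_iT_{zz}\,dx .$$
Step 2 and dominated convergence give $c\le h_i\le C$, $q_i\to0$ and $\bar\xi_i-\xi_i\to0$. From $\operatorname{div}T=0$ and (12),
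$$h_i'=o(\mathcal E),\qquad q_i'=\sum_{j\ne i}\Phi_{ij}\,\omega_{ij}+o(\mathcal E),$$
$$h_i\bar\xi_i'=q_i+\int(x-\bar\xi_i)(T\nabla\chi_i)_z\,dx=q_i+O(D\mathcal E).$$

*The virial argument.* Let $\bar\omega_{ij}=\omega_{ij}+o(1)$ be the unit vector along $\bar\xi_i-\bar\xi_j$. Put $A_i=\sum_{l\ne i}h_l\bar\omega_{il}$, and
$$\mathcal M=\sum_{i<j}h_ih_j|\bar\xi_i-\bar\xi_j|,\qquad\mathcal V=\sum_{i<j}\bar\omega_{ij}\cdot(h_jq_i-h_iq_j)=\sum_iq_i\cdot A_i .$$
Since $|\bar\xi_i|=o(z)$, we have $\mathcal M'=\mathcal V+o(z)\mathcal E$. Moreover
$$\mathcal V'=\sum_{i<j}\Phi_{ij}\,\bar\omega_{ij}\cdot(A_i-A_j)+\sum_{i<j}\bar\omega_{ij}'\cdot(h_jq_i-h_iq_j)+o(\mathcal E).$$

Convexity of $|\cdot-\bar\xi_l|$ gives $\bar\omega_{ij}\cdot(A_i-A_j)\ge h_i+h_j$. So the first sum is at least $c\mathcal E$.

Let $\Pi$ be the orthogonal projection onto $\bar\omega_{ij}^\perp$. Then
$$\bar\omega_{ij}'=\frac{\Pi(h_jq_i-h_iq_j)}{h_ih_j|\bar\xi_i-\bar\xi_j|}+O(\mathcal E).$$
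Since $q_i\to0$, the second sum is at least $-o(\mathcal E)$.

Thus $\mathcal V'\ge c\mathcal E$ for large $z$. As $\mathcal V\to0$, it follows that $\mathcal V\le0$. Finally,
$$(\mathcal M-z\mathcal V)'=o(z)\mathcal E-z\mathcal V'\le0.$$
Hence $\mathcal M\le\mathcal M-z\mathcal V\le C$. This contradicts $D\to\infty$, so $n=1$.

### Step 4. Proof of Theorem 1

Let $\xi$ be the only strand. Define $h$, $q$ and $\bar\xi$ as above, with $\psi$ in place of $\chi_i$. By (10), the quantities $h'$, $q'$ and $(h\bar\xi)'-q$ are $O(e^{-cz})$. As before, $q\to0$, $h\ge c$ and $\bar\xi-\xi\to0$. So there are $H_j>0$ and a horizontal vector $a_j$ with
$$h=H_j+O(e^{-cz}),\qquad q=O(e^{-cz}),\qquad\bar\xi=a_j+O(e^{-cz}). \tag{13}$$
In particular $\xi\to a_j$. With (3), Lemma 5.3 and Step 2, this proves conclusions 1 and 2.

Let $Y$ be a Killing field, with skew linear part $A$. Then $\operatorname{div}(TY)=0$. On the section $z=t$ of the $j$-th end,
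$$Y=Y(a_j)+tAe_z+A(x-a_j).$$
As $t\to\infty$, the flux of the first term tends to $H_j\tau_j\cdot Y(a_j)$. The flux of the second is $t\,q\cdot Ae_z\to0$. The flux of the third tends to $0$, because all limits are rotationally symmetric. Between the ends, $T$ is exponentially small. The divergence theorem therefore gives $\sum H_j\tau_j\cdot Y(a_j)=0$, which is conclusion 3.

By conclusion 1, $u$ has linear growth. If $e$ is orthogonal to all the $\tau_j$, then $u<\frac12$ on a half-space $\{X\cdot e>C\}$, and Theorem 4 applies. If $k=2$, then $\tau_2=-\tau_1$. So $u$ is cylindrical, and Corollary 5 applies. ∎

## 7. Exponential convergence for the planar cubic equation

Let $N=2$ and $p=3$. We use the following result.

**Theorem (Wei–Yang [WY, Theorems 1.1 and 1.2]).** *Up to translation, a cylindrical solution is one of the following:*

- *the ground state, with $H=0$;*
- *the line soliton $w=\sqrt2\operatorname{sech}x$, with $H=\frac43$;*
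- *for $0<H<\frac43$, a unique Dancer solution $U_H$.*

*The function $U_H$ is even in both variables and has least period $2L(H)$ in $z$. It satisfies $\partial_xU_H<0$ for $x>0$, and $\partial_zU_H<0$ for $0<z<L(H)$. The half-period $L(H)$ decreases strictly from $\infty$ to $\pi/\sqrt3$.*

Let $U=U_H$, $L=L(H)$ and $\Sigma=\mathbb R\times(0,L)$. On $H^1(\Sigma)$ define
$$\mathcal Q(g)=\int_\Sigma|\nabla g|^2-f'(U)g^2 .$$
Let $\mathcal X$ be the space of functions $g\in H^1(\Sigma)$ that are even in $x$ and satisfy $\int gU_{zz}\,dx=0$ on both boundary lines. Note that $U_z\in\mathcal X$.

**Lemma 7.1.** *For $g\in\mathcal X$, $\ \mathcal Q(g)\ge c\operatorname{dist}_{H^1}(g,\mathbb RU_z)^2$.*

*Proof.* We use an elementary fact: if a quadratic form has index one, then every two-dimensional subspace on which it is nonpositive contains a nonzero element of its kernel.

We first show that $\mathcal Q$ has index one. Minimize $\|v\|_{H^1(\Sigma)}/\|v\|_{L^4(\Sigma)}$, using Steiner symmetrization in $x$ for compactness. This gives a positive Neumann solution $v$ of index one. By reflection and the classification, $v$ is a translate of $w$ or of a Dancer solution with half-period $L/l$, for some integer $l\ge1$.

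Since $L>\pi/\sqrt3$, the soliton $w$ has index at least two on $\Sigma$. If $l\ge2$, the restrictions of $v_z$ to two substrips span a null subspace. This subspace would contain a nonzero kernel element with zero Cauchy data on $z=0$, which is impossible. So $l=1$, and $v$ is a translate of $U$.

Next, $\mathcal Q(U_z,g)=0$ for all $g\in\mathcal X$. Also, $\mathcal Q$ is a compact perturbation of the squared $H^1$ norm. If the lemma fails, then $\mathcal Q\le0$ on a two-dimensional subspace of $\mathcal X$. So $\mathcal X$ contains a kernel element $g\ne0$.

This $g$ is a second Neumann eigenfunction on the half-strip $\Sigma\cap\{x>0\}$. By Courant's theorem it has exactly two nodal domains there.

Each nodal domain meets the side $x=0$. Indeed, $-U_x>0$ is the principal eigenfunction, with eigenvalue $0$, of the problem with a Dirichlet condition on that side.

Each nodal domain also meets both sides $z=0$ and $z=L$. Indeed, on each of these sides $U_{zz}$ has a strict sign by Hopf's lemma, $\int gU_{zz}\,dx=0$, and $g\not\equiv0$ by unique continuation.

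But two disjoint connected relatively open subsets of the half-strip cannot both meet all three sides, because $K_{3,3}$ is not planar. ∎

**Proof of Theorem 2.** Fix an end, with $a_j=0$ and $\tau_j=e_z$. By Theorem 1 and [WY], all its limits are translates $U^\theta=U(x,z-\theta)$ of a single solution $U$. This $U$ is $w$ or $U_{H_j}$.

Let $\tilde u$ be $\psi u$, cut off smoothly so that it vanishes for $z\le1$. Then $\tilde u\le Ce^{-c|x|}$ and $\Delta\tilde u+f(\tilde u)=O(e^{-c|x|-c|z|})$. By (13), for $z\ge0$,
$$\int T_{zz}[\tilde u]\,dx=H[U]+O(e^{-cz}),\qquad\int x\,T_{zz}[\tilde u]\,dx=O(e^{-cz}). \tag{14}$$

For $t\ge0$ put
$$\delta(t)=\min_\theta\ \sup_{|z-t|\le1}|\tilde u-U^\theta|,$$
and let $\theta(t)$ be a minimizer. Then $\delta(t)\to0$. When $U$ is a Dancer solution, analyticity and compactness give
$$\operatorname{dist}\big(\theta(t),\theta(t')\big)\le C\big(\delta(t)+\delta(t')\big)\quad\text{in }\mathbb R/2L\mathbb Z,\qquad|t-t'|\le1. \tag{15}$$
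It therefore suffices to show that $\delta$ decays exponentially. Suppose that it does not.

*Construction of a Jacobi field.* Choose $s_n$ with $\delta(s_n)\ge ne^{-s_n/n}$, and let $t_n$ maximize $\delta(t)e^{-|t-s_n|/n}$. Put $\delta_n=\delta(t_n)$. Then
$$\delta_n\ge ne^{-t_n/n},\qquad t_n\to\infty,\qquad\delta(t)\le\delta_ne^{|t-t_n|/n}.$$
Define
$$\phi_n(x,z)=\delta_n^{-1}\big(\tilde u-U^{\theta(t_n)}\big)(x,z+t_n).$$
By (15), $|\phi_n|\le C(1+|z|)e^{|z|/n}$. The equation then gives
$$|(1-\Delta)\phi_n|\le Ce^{-c|x|}(1+|z|)e^{|z|/n}.$$
Convolution with $G$ gives a bound of the same form for $|\phi_n|+|\nabla\phi_n|$.

A subsequence converges to a solution $\phi$ of the linearized equation at a translate of $U$. After a shift in $z$, we may take this translate to be $U$. Minimality of $\theta(t_n)$ gives $\phi\notin\mathbb RU_z$. Moreover, for every $t$ there is $a(t)$ such that
$$|\phi-a(t)U_z|+|\nabla(\phi-a(t)U_z)|\le Ce^{-c|x|}(1+|z-t|). \tag{16}$$

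The errors in (14) are $o(\delta_n^2)$ near $z=t_n$. Linearizing (14) gives
$$\int(U_{zz}\phi-U_z\phi_z)\,dx=0,\qquad\int x\big(U_x\phi_x-U_z\phi_z-f(U)\phi\big)dx=0. \tag{17}$$

*The odd part vanishes.* Let $\phi^o$ be the part of $\phi$ that is odd in $x$. By (16), $|\phi^o|\le Ce^{-c|x|}$. The quotient $\sigma=\phi^o/U_x$ is smooth and solves $\operatorname{div}(U_x^2\nabla\sigma)=0$. As in [BCN], for every cutoff $\zeta$,
$$\int U_x^2|\nabla\sigma|^2\zeta^2\le4\int(\phi^o)^2|\nabla\zeta|^2 .$$
Letting $\zeta\to1$ shows that $\sigma$ is constant. The second identity in (17) then reads $-\sigma H[U]=0$. So $\phi$ is even in $x$.

*The case $U=w$.* Here $\phi$ is bounded. By [DKPW, Lemma 2.1], the bounded solutions of the linearized equation that are even in $x$ are
$$\phi=\operatorname{sech}^2x\,\big(A\cos\sqrt3z+B\sin\sqrt3z\big).$$
The first variation of $\int T_{zz}\,dx$ at $w$ vanishes identically. Expanding (14) to second order therefore gives
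$$0=\int\big(\phi_x^2-\phi_z^2-f'(w)\phi^2\big)dx=-3(A^2+B^2)\int\operatorname{sech}^4x\,dx .$$
So $\phi=0$, a contradiction.

*The periodic case.* On the lines $z=lL$, $l\in\mathbb Z$, we have $U_z=0$. By (17), $\int\phi\,U_{zz}\,dx=0$ there. So, after reflection, Lemma 7.1 applies to $\phi$ on each strip $\Sigma_l=\mathbb R\times(lL,(l+1)L)$. Put
$$I_l=\int_{\{z=lL\}}\phi\,\phi_z\,dx,\qquad\epsilon_l=\operatorname{dist}_{H^1(\Sigma_l)}(\phi,\mathbb RU_z).$$
Integration by parts and Lemma 7.1 give $I_{l+1}-I_l\ge c\,\epsilon_l^2$.

Adding a multiple of $U_z$ to $\phi$ does not change $I_l$. So (16) and the trace inequality give $|I_l|\le C\epsilon_l\le C$. Hence $\sum\epsilon_l^2<\infty$, and therefore $I_l\to0$ as $l\to\pm\infty$.

Since $I_l$ is nondecreasing, it vanishes identically. Then every $\epsilon_l$ vanishes, so $\phi\in\mathbb RU_z$. This contradiction completes the proof. ∎
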